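\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newcommand{\occ}{\mathit{occ}}
\newcommand{\Occ}{\mathit{Occ}}
\newcommand{\cl}{\mathit{cl}}
\newcommand{\ext}{\mathit{ext}}
\newcommand{\slink}{\mathit{slink}}
\newcommand{\hd}{\mathit{hd}}
\newcommand{\nxt}{\mathit{next}}
\newcommand{\agr}{\mathit{agr}}
\newcommand{\CDAWG}{\mathit{CDAWG}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}:}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Bundled CDAWG: optimal-time repetition-aware indexing and a tight bound for random access}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present a self-index, the \emph{bundled CDAWG}, that stores a text $T$ of length $n$ in $O(\kappa_T)$ words. Here $\kappa_T$ is the number of minimal rare words that occur in $T$. It never exceeds the size of the compact directed acyclic word graph (CDAWG) of $T$ or of its reversal, and it can be smaller than both by a factor of $\Theta(\sqrt n)$. With alphabet size $\sigma$ and word size $w$, the index counts a packed pattern of length $m$ in $O(1+m\log\sigma/w)$ time and reports its $\occ$ occurrences in $O(\occ)$ further time, which is optimal. It extracts a substring of length $m$ in $O(\log n+m\log\sigma/w)$ time. We prove that the term $\log n$ is also optimal: for polynomial alphabets and $w=\Theta(\log n)$, every data structure of size linear in the CDAWG needs $\Omega(\log n)$ cell probes per access. The same proof shows that random access to a straight-line program of size $g$ in $O(g)$ words needs $\Omega(\log n)$ probes, even for binary strings, which answers a long-standing question.
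\end{abstract}

\section{Introduction}

\runin{Background}
A self-index replaces a text $T$ of length $n$ and supports two operations. Operation \texttt{find} lists the $\occ$ occurrences of a pattern of length $m$, and \texttt{extract} returns a substring of length $m$. A machine word of $w$ bits holds $\Theta(w/\log\sigma)$ characters. Hence the best possible time for \texttt{find} is $O(1+m\log\sigma/w+\occ)$, the time to read the pattern and write the answer.

\runin{Compression measures for highly repetitive text}
The size of an index for repetitive data is usually expressed by one of the following measures:
\begin{itemize}
\item the size $g_T$ of the smallest straight-line program (SLP) for $T$,
\item the number $r_T$ of runs in the Burrows--Wheeler transform of $T$,
\item the substring complexity $\delta_T$, or
\item the numbers $e^r_T$ and $e^\ell_T$ of right- and left-extensions of maximal repeats, which are the sizes of the CDAWGs~\cite{blumer} of $T$ and of its reversal.
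\end{itemize}
We write $\tilde e_T=e^r_T+e^\ell_T$ and $e_T=\min\{e^r_T,e^\ell_T\}$. We use one more quantity, the number $\kappa_T$ of substrings of $T$ that occur less often than each of their proper substrings. These are the \emph{minimal rare words}~\cite{bc-rare} that occur in $T$. Inenaga \emph{et al.}~\cite{maw} bounded their number by the CDAWG size. To our knowledge, no index of size $O(\kappa_T)$ was known.

\runin{Repetition-aware indexes}
Nishimoto and Tabei~\cite{nt} support \texttt{find} in $O(m+\occ)$ time and $O(r_T)$ words for polylogarithmic alphabets. Gagie, Navarro, and Prezza~\cite{gnp} reach the optimal packed time, in $O(r_T(w/\log\sigma)\log\log_w(\sigma+n/r_T))$ words. In $O(\delta_T\log(n/\delta_T))$ words the best known time is $O(m+(\occ+1)\log^\epsilon n)$; see~\cite{kosolobov}.

For \texttt{extract}, Bille \emph{et al.}~\cite{bille} obtain $O(\log n+m)$ time in $O(g_T)$ words. Duyster and Kociumaka~\cite{dk} refine this to $O(1+\log\frac{n\log\sigma}{g_T\log n}+m\log\sigma/w)$. The lower bounds of Verbin and Yu~\cite{vy} and of~\cite{dk} give at most $\Omega(\log n/\log\log n)$. Whether $o(\log n)$ time is possible in $O(g_T)$ words is named in~\cite{dk} as the most important open problem on this subject.

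\runin{Previous approaches}
Takagi \emph{et al.}~\cite{takagi} introduced the linear-size CDAWG, which improved on an index of Belazzougui \emph{et al.}~\cite{composite}. It takes $O(\tilde e_T)$ words and supports \texttt{find} in $O(m\log\sigma+\occ)$ time and \texttt{extract} in $O(\log n+m)$ time. Belazzougui and Cunial~\cite{bc-st,bc-label} achieved $O(e_T)$ words and $O(m+\occ)$ time, and showed that $g_T=O(e_T)$. Inenaga~\cite{inenaga} gave a simpler index for the pointer machine. All these indexes store every edge of a CDAWG and process the pattern one character at a time.

\runin{Main results}
We remove both restrictions. In the table, $\alpha=\Theta(w/\log\sigma)$.
\begin{center}
\begin{tabular}{llll}
\hline
 & words & \texttt{find} & \texttt{extract}\\
\hline
\cite{takagi} & $O(\tilde e_T)$ & $O(m\log\sigma+\occ)$ & $O(\log n+m)$\\
\cite{bc-label} with~\cite{dk} & $O(e_T)$ & $O(m+\occ)$ & $O(\log n+m/\alpha)$\\
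Theorem~\ref{thm:main} & $O(\kappa_T)$ & $O(1+m/\alpha+\occ)$ & $O(\log n+m/\alpha)$\\
\hline
\end{tabular}
\end{center}
We always have $\kappa_T\le e_T$, and there are texts with $\kappa_T=\Theta(\sqrt n)$ and $e_T=\Theta(n)$. The optimal time for \texttt{find} is new even in $O(\tilde e_T)$ words. Like $e_T$, the measure $\kappa_T$ can be much larger than $r_T$ and $\delta_T$, so indexes based on those measures can still be smaller than ours.

Theorem~\ref{thm:lower} shows that random access in $O(\tilde e_T)$ words requires $\Omega(\log n)$ time. Thus, for polynomial alphabets and $w=\Theta(\log n)$, the space and both query times of our index are optimal in the worst case. The theorem also gives an $\Omega(\log n)$ bound for binary SLPs in linear space, so the bound of Bille \emph{et al.}\ cannot be improved.

\section{Preliminaries}

\subsection{Basic definitions and notations}

\runin{Strings}
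The text $T=T[1..n]$, $n\ge2$, is over the alphabet $\{0,\dots,\sigma-1\}$ with $2\le\sigma\le n^{O(1)}$. As in~\cite{takagi}, it ends with a unique character \$. We work on a word RAM with $w\ge\log n$, and patterns and extracted substrings are packed. We fix an integer $\alpha$ with $1\le\alpha\le n$ and $\alpha=O(w/\log\sigma)$, so that $\alpha$ characters fit in $O(1)$ words. Let $\Occ(U)$ be the set of starting positions of $U$ in $T$. Let $f(U)=|\Occ(U)|$, with $f(\varepsilon)=n+1$.

\runin{Closures and maximal strings}
The \emph{extent} $\ext[x,y]$ of a nonempty interval of $T$ is obtained by adding to $[x,y]$ the left and right contexts that are common to all occurrences of $U=T[x..y]$. The substring on the extent is the \emph{closure} $\cl(U)$. We use two standard facts~\cite{blumer}.
\begin{itemize}
\item[(F1)] If $[x,y]\subseteq[x',y']$, then $\ext[x,y]\subseteq\ext[x',y']$. The extents are equal iff $f(T[x..y])=f(T[x'..y'])$, and this holds iff $[x',y']\subseteq\ext[x,y]$.
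\item[(F2)] $U$ occurs exactly once in $\cl(U)$, and $\Occ(U)$ is a translate of $\Occ(\cl(U))$.
\end{itemize}
For an interval of a substring of $T$, we take the extent around any occurrence of that substring. The extent may then reach outside the substring.

The \emph{maximal strings} are $\varepsilon$ and all closures. They are $T$ and the \emph{maximal repeats}. The numbers $e^r_T$ and $e^\ell_T$ count the substrings $yc$ and $cy$, respectively, where $y$ is a maximal repeat and $c$ is a character.

\begin{definition}\rm
A \emph{core} is a nonempty substring $X$ of $T$ with $f(X)<f(U)$ for all proper substrings $U$ of $X$. The number of cores is $\kappa=\kappa_T$.
\end{definition}

Every character of $T$ is a core, and every nonempty substring contains a core with the same closure. In particular, there are at most $\kappa+1$ maximal strings.

\subsection{CDAWGs}

The nodes of $\CDAWG(T)$ are the maximal strings. For each right-extension $yc$ of a maximal repeat $y$, there is an edge from $y$ to $u=\cl(yc)$. Its label is the suffix of $u$ that begins at this $c$. The \emph{suffix link} $\slink(u)$ of $u\ne\varepsilon$ is the longest proper suffix of $u$ that is maximal. These links form the \emph{link tree}, rooted at $\varepsilon$, in which the ancestors of $u$ are its maximal suffixes. A node counts as its own ancestor, and we put $|\slink(\varepsilon)|=-1$. The CDAWG has $O(n)$ edges and can be built in $O(n)$ time~\cite{narisawa}.

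\subsection{Standard tools}

The following structures take linear space, are built in linear expected time, and answer queries in $O(1)$ worst-case time: dictionaries~\cite{fks}, range minima~\cite{lca}, level ancestors~\cite{la}, and fusion trees for rank queries on $O(w)$ keys~\cite{pt}.

A \emph{retrieval table} maps $N$ keys of $O(w)$ bits to values of $b\ge1$ bits, and may answer arbitrarily on other keys. By minimal perfect hashing~\cite{ht} it takes $O(Nb+w)$ bits, with the same construction and query times.

Substrings are hashed by their Karp--Rabin fingerprints~\cite{kr}. The fingerprint of $U$ consists of $|U|$ and the integer encoded by $U$, taken modulo a prime $q$. A random prime of $O(\log n)$ bits gives distinct fingerprints to all distinct substrings of $T$ with probability at least $1-1/n$. We fix such a prime. For a packed string of length $m$, we compute the prefix residues and the powers of the base at all multiples of $\alpha$ in $O(1+m/\alpha)$ time. The fingerprint of any of its substrings then takes $O(1)$ time.

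\subsection{Synchronizing sets}

Kempa and Kociumaka~\cite{kk} proved the following. For a string $W$ of length $N$ and $1\le\tau\le N/2$, one can find in $O(N)$ time a set of $O(N/\tau)$ positions with two properties. Whether $x$ belongs to the set depends only on $W[x..x+2\tau-1]$. For $x\le N-3\tau+2$, the set misses $[x,x+\tau-1]$ iff $W[x..x+3\tau-2]$ has a period at most $\tau/3$. We use this as follows.

\begin{proposition}\label{prop:sync}
Let $n\ge3\tau-1$. Consider a list of substrings of $T$, of total length $N$, in which every substring of $T$ of length $3\tau-1$ occurs. In $O(N)$ time we can find a set $\cM$ of strings of length $2\tau$ such that:
\begin{itemize}
\item[(a)] a substring of $T$ of length at least $3\tau-1$ contains no member of $\cM$ iff it has a period at most $\tau/3$;
\item[(b)] members of $\cM$ occur $O(N/\tau)$ times in the list.
\end{itemize}
\end{proposition}

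\begin{proof}
Apply the cited result to the concatenation of the list, and let $\cM$ consist of the strings of length $2\tau$ at the chosen positions. This gives (b), and (a) for length $3\tau-1$. By the periodicity lemma, two consecutive windows of that length with periods at most $\tau/3$ have the same shortest period. This gives (a) in general.
\end{proof}

\section{The proposed data structure: bundled CDAWG}

\subsection{Outline}

We store one record per core instead of one per edge. To find a pattern, we locate in it a core with the same closure (Section~\ref{sec:search}). We then read the closure around that core to verify the match (Section~\ref{sec:read}), and report the occurrences of the closure (Section~\ref{sec:report}).

Let $u\ne\varepsilon$ be maximal. Each core with closure $u$ occurs once in $u$, and no such core contains another. They therefore occupy intervals $[i_1,j_1],\dots,[i_k,j_k]$ of $u$ with $i_1<\dots<i_k$ and $j_1<\dots<j_k$. Put $i_0=0$, $j_{k+1}=|u|+1$, and
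\[
Y_t=u[i_t+1..j_{t+1}-1]\qquad(0\le t\le k).
\]
We name a core by the pair $(u,t)$. The symbols $k,i_t,j_t,Y_t$ always refer to the maximal string under discussion.

\begin{lemma}\label{lem:structure}
(a) $u[x..y]$ has closure $u$ iff $[x,y]$ contains some $[i_t,j_t]$.
(b) Each $Y_t$ is a maximal repeat shorter than $u$, and $Y_k=\slink(u)$.
(c) If $i_t<j_t$, then $u[i_t+1..j_t-1]$ is a maximal repeat.
\end{lemma}

\begin{proof}
(a) By (F1), the closure is $u$ iff $f(u[x..y])=f(u)$. The minimal intervals with this frequency are the cores of $u$.

(b) The interval of $Y_t$ is maximal among the subintervals of $u$ that contain no core of $u$, so $f(Y_t)>f(u)$. If $Y_t\ne\varepsilon$, its extent lies in $u$ and has the same frequency, so it contains no core of $u$ either. Hence $Y_t$ is its own closure. Suffixes of $u$ longer than $Y_k$ have closure $u$.

(c) Write the core as $aZc$. If every occurrence of $Z$ were preceded by $a$, then $f(aZc)=f(Zc)$, which is impossible for a core. The right side is symmetric.
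\end{proof}

The \emph{bundled CDAWG} stores $|u|$, $f(u)$, the numbers $i_t,j_t$, and pointers to the $Y_t$, for every $u$. This takes $O(\kappa)$ words. The next lemma shows that each core stands for a bundle of edges whose sources form a path in the link tree.

\begin{lemma}\label{lem:edges}
The right-extensions $yc$ of a maximal repeat $y$ correspond bijectively to the cores $(u,t)$ such that $y$ is an ancestor of $Y_{t-1}$ and $|y|\ge j_t-i_t$. Under this bijection, $\cl(yc)=u$ and $yc=u[j_t-|y|..j_t]$.
\end{lemma}

\begin{proof}
Let $u=\cl(yc)$ and $yc=u[x..x']$. The interval $[x,x']$ contains a core $(u,t)$. The interval $[x,x'-1]$ contains no core of $u$, because $f(y)>f(yc)$. Hence $x'=j_t$ and $i_{t-1}<x\le i_t$, which are the stated conditions.

Conversely, the conditions imply that $u[j_t-|y|..j_t]$ is a right-extension of $y$ that contains the core $(u,t)$. So its closure is $u$, and by (F2) it determines $t$.
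\end{proof}

\begin{lemma}\label{lem:size}
$\kappa_T\le e_T$ for every $T$, and there are texts with $\kappa_T=\Theta(\sqrt n)$ and $e_T=\Theta(n)$.
\end{lemma}

\begin{proof}
The inequality is essentially from~\cite{maw}. By Lemma~\ref{lem:edges} with $y=Y_{t-1}$, distinct cores give distinct right-extensions. The argument for left-extensions is symmetric.

For the gap we adapt an example of~\cite{inenaga}. With distinct characters, let
\[
T=\prod_{j=1}^{h}(c_ja_1\cdots a_j)\ \prod_{j=1}^{h}(b_j\cdots b_1d_j)\ \$ .
\]
A substring either contains a character that occurs once, or is of the form $a_x\cdots a_y$ or $b_y\cdots b_x$ and has the frequency of $a_y$ or $b_y$. So the only cores are the $4h+1$ characters. For $j<h$, the maximal repeat $a_1\cdots a_j$ has $h-j+1$ left-extensions, and $b_j\cdots b_1$ has as many right-extensions. Thus $e_T=\Theta(h^2)=\Theta(n)$.
\end{proof}

\subsection{Reporting occurrences}\label{sec:report}

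\begin{lemma}\label{lem:report}
In $O(\kappa)$ words, we can list $\Occ(y)$ in $O(f(y))$ time for any maximal string $y\neq\varepsilon$.
\end{lemma}

\begin{proof}
We have $\Occ(T)=\{1\}$. Every occurrence of a repeat $y$ is followed by a character. So $\Occ(y)$ is the disjoint union of the sets $\Occ(u)+j_t-|y|-1$ over the cores $(u,t)$ of Lemma~\ref{lem:edges}, and there are at least two such cores.

Sort all cores by the preorder number of $Y_{t-1}$ in the link tree, and give them the values $j_t-i_t$. The required cores are the entries of value at most $|y|$ in one range. Range minimum queries list them in $O(1)$ time each. The recursion tree has $f(y)$ leaves and no unary nodes.
\end{proof}

\subsection{Reading around a core}\label{sec:read}

Write each maximal string as $u=Q_0\,u[i_1]\,Q_1\cdots u[i_k]\,Q_k$. Then $Q_t$ is a prefix of $Y_t$. This factorization is a mirror image of an LZ-End parse~\cite{lzend}. We call the characters $u[i_t]$ and the nonempty $Q_t$ \emph{pieces}. A \emph{bookmark} $p$ is the start of a piece, and $S_p$ is the suffix of $u$ that begins there. There are $O(\kappa)$ bookmarks. As in the grammar traversals of~\cite{gasieniec,bc-label}, we will climb back from a deep descent without having walked down it.

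\begin{lemma}\label{lem:bookmark}
In $O(\kappa)$ words, we can output the prefix of length $\ell$ of any $S_p$ in $O(1+\ell/\alpha)$ time.
\end{lemma}

\begin{proof}
We store the first $\alpha$ characters of each $S_p$, which handles $\ell\le\alpha$.

\emph{A forest.} If $|S_p|\ge\alpha$, consider the piece that contains the $\alpha$th character of $S_p$. Let it end at position $b(p)\ge\alpha$ of $S_p$, and let $\nxt(p)$ be the following bookmark, if there is one. Store $E_p=S_p[b(p)-\alpha+1..b(p)]$.

If the piece is a $Q_t$ of length at least $\alpha$, let $L_p$ be the part of $S_p$ before it, and let the \emph{parent} of $p$ be the first bookmark of $Y_t$. Otherwise $p$ is a root and $L_p=S_p[1..b(p)]$. We always have $|L_p|<2\alpha$, and $|L_p|\ge\alpha$ at a root. Parents lie in shorter maximal strings, so this defines a forest.

Let $p=p_0,p_1,\dots,p_g$ be the path from $p$ to its root. Put
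\[
\Lambda_p=L_{p_0}\cdots L_{p_g},\qquad o_d=|L_{p_0}\cdots L_{p_{d-1}}|,\qquad \beta_d=o_d+b(p_d).
\]
Then $\beta_g=|\Lambda_p|$. For $d<g$, the part of $S_{p_d}$ after $L_{p_d}$ and up to position $b(p_d)$ is a prefix of $S_{p_{d+1}}$. Induction on $d$ gives, for positions $x$ of $S_p$,
\begin{equation}\label{eq:copy}
S_p[x]=S_{p_d}[x-o_d]\quad\text{if $x>o_d$ and $x\le\beta_{d'}$ for all $d'<d$.}
\end{equation}
Each $p$ stores $|\Lambda_p|$, the shortest product $L_{p_0}\cdots L_{p_{d-1}}$ of length at least $\alpha$, and a pointer to $p_d$. With these we can output a prefix of $\Lambda_p$ at a rate of at least $\alpha$ characters per step.

\emph{Jumps.} Let the \emph{jump} of $p$ be the first $p_d$ with $\beta_d\le\beta_0-\alpha$, if there is one. Repeated jumps from $p$ visit $p_{d_0},\dots,p_{d_r}$, where $d_0=0$. Put $\gamma_s=\beta_{d_s}$, so that $\gamma_{s+1}\le\gamma_s-\alpha$. By induction on $s$, we have $\beta_d>\gamma_s-\alpha$ for all $d<d_{s+1}$, where $d_{r+1}=g+1$. Therefore \eqref{eq:copy} shows that $S_p$ consists of the following parts, from left to right.
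\begin{itemize}
\item Positions $1,\dots,\gamma_r-\alpha$ spell a prefix of $\Lambda_p$.
\item For $s=r,\dots,0$, positions $\gamma_s-\alpha+1,\dots,\gamma_s$ spell $E_{p_{d_s}}$. The positions after them, up to $\gamma_{s-1}-\alpha$ (up to $|S_p|$ if $s=0$), spell a possibly empty prefix of $S_{\nxt(p_{d_s})}$.
\end{itemize}
Level ancestor queries on the forest of jumps give $p_{d_r},\dots,p_{d_0}$ in $O(1)$ time each, and $o_d=|\Lambda_p|-|\Lambda_{p_d}|$. We output the parts in order, with a recursive call for each prefix of an $S_{\nxt(\cdot)}$, and stop after $\ell$ characters.

Each recursive call directly follows the output of a complete string $E$, so there are $O(1+\ell/\alpha)$ calls. In each call, all but $O(1)$ steps output at least $\alpha$ characters.
\end{proof}

Symmetrically, the parts of $u$ between the positions $j_t$ are suffixes of the $Y_t$. We also store the mirror image of the above structure, which reads leftwards from any $j_t$. Reading rightwards from $i_t$ and leftwards from $j_t$ gives the following.

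\begin{lemma}\label{lem:around}
In $O(\kappa)$ words, given a core $(u,t)$ and $1\le x\le i_t\le j_t\le y\le|u|$, we can output $u[x..y]$ in $O(1+(y-x)/\alpha)$ time.
\end{lemma}

\subsection{Finding a core of the pattern}\label{sec:search}

Let $\rho=\lfloor\alpha^{1/5}\rfloor$, $D=\rho^5=\Theta(\alpha)$, and $\tau=\rho^2$. We will examine only $O(1+m/D)$ substrings of the pattern $P$, whose ends lie near a grid of spacing $D$. We must be able to recognize a core from any such substring that narrowly surrounds it. There are $D$ possible shifts of the grid, and we cannot afford $\log D$ bits for each. So we first move the grid points to positions that depend on the content of $P$.

\runin{Keys}
We use two sets $\cM$ and $\cM'$ from Proposition~\ref{prop:sync}, chosen in Lemma~\ref{lem:keys}. A position $x$ of a string is \emph{left-aligned} if the first occurrence of a member of $\cM$ starting at or after $x$ exists and starts at a position congruent to $x$ modulo $\tau$. Symmetrically, $x$ is \emph{right-aligned} if the last occurrence of a member of $\cM'$ ending at or before $x$ exists and ends at a position congruent to $x$.

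An interval of $L$ positions in which $c$ occurrences of members of $\cM$ start has at most $L/\tau+c+1$ left-aligned positions. This follows by splitting the interval after each start. The symmetric bound holds for right-aligned positions.

\begin{definition}\rm
Let a core occupy $[i,j]$ in its closure $v$. A position $x$ of $v$ is \emph{left-admissible} if $0\le i-x<2D$, and either $i-x<3\tau$ or $x$ is left-aligned in $v$. A position $y$ of $v$ is \emph{right-admissible} if $0\le y-j<2D$, and either $y-j<3\tau$ or $y$ is right-aligned in $v$. The \emph{keys} of the core are the strings $v[x..y]$ such that $x$ is left-admissible and one of the following holds:
\begin{itemize}
\item[(A)] $y$ is right-admissible, and $y-x+1$ is within $2\tau$ of a multiple of $D$;
\item[(B)] for some $a\in\{0,\dots,4\}$, $\rho^a$ divides $y-x+1$ and $0\le y-j<2\rho^{a+1}$.
\end{itemize}
\end{definition}

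\begin{lemma}\label{lem:keys}
We can choose $\cM$ and $\cM'$ so that there are $O(\kappa\rho^4)$ keys.
\end{lemma}

\begin{proof}
A substring of length $3\tau-1$ contains a core with the same closure $v$. It therefore occurs in $v$ within distance $3\tau$ of the start $i$ of that core. In particular, there are $O(\kappa\tau)$ such substrings.

Choose $\cM$ for the list of the windows $v[i-3D..i+3D]$ of all cores, where windows are clipped to $v$. The list has length $O(\kappa D)$. So the number of pairs of a core and a left-admissible position is $O(\kappa(\tau+D/\tau))=O(\kappa\rho^3)$. Each pair gives $O(\rho)$ keys of type (B).

Now consider type (A). For each $y$ there are $O(\tau)$ choices of $x$. Hence each core has $O(\tau^2)=O(\rho^4)$ keys with $y-j<3\tau$. In the remaining keys, $y$ is right-aligned. For each of the $O(\kappa\rho^3)$ pairs above, the possible $y$ lie in $O(1)$ intervals of length $O(\tau)$, which we call \emph{slots}. The slots do not depend on $\cM'$.

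Choose $\cM'$ for the list of all slots, with multiplicity and extended by $2\tau$ to the left, together with the windows $v[i-3\tau..i+3\tau]$. This list has length $O(\kappa\rho^3\tau)$. So the slots contain $O(\kappa\rho^3)$ right-aligned positions in total.
\end{proof}

We store a dictionary that maps the fingerprint of each core to its name. We also store a retrieval table that maps the fingerprint of each key $v[x..y]$ to the offsets $(i-x,\,y-j)$. If a string is a key of several cores, all of them have the same closure, and we keep any one. The table takes $O(\kappa\rho^4\log(2\rho))=O(\kappa\alpha)$ bits, which is $O(\kappa)$ words. Rounding at constantly many scales and storing short offsets in place of pointers follows the prefix search of~\cite{bbpv}.

To \emph{probe} an interval $[I,J]$ of $P$, we retrieve two offsets for $P[I..J]$, trim the interval by them, and look up the result in the dictionary. This takes $O(1)$ time. Suppose that $P$ occurs in $T$. Then any answer is a true core inside $[I,J]$, and its record gives its extent. If $P[I..J]$ is a key, the probe returns a core whose extent is $\ext[I,J]$.

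\runin{Cuts}
For each $x\equiv1\pmod D$ in $[1,m]$, let $s$ be the first start of a member of $\cM$ in $P$ at or after $x$. If $s$ exists and $x+3\tau-2\le m$, we place a \emph{left cut} at $x+((s-x)\bmod\tau)$. Otherwise we place it at $x$. Position $1$ is also a left cut. Symmetrically, using $\cM'$, each $x\equiv0\pmod D$ in $[1,m]$ gives a \emph{right cut} in $[x-\tau+1,x]$. For any left cut $I$ and right cut $J$, the number $J-I+1$ is within $2\tau$ of a multiple of $D$.

\begin{lemma}\label{lem:cuts}
Let $P$ occur in $T$. With $O(\kappa)$ words, we can compute the cuts in $O(1+m/\alpha)$ time. Let a core occupy $[i,j]$ in $P$. If the last left cut $I\le i$ lies in $\ext[i,j]$, it is left-admissible for the core. If the first right cut $J\ge j$ exists and lies in $\ext[i,j]$, it is right-admissible.
\end{lemma}

\begin{proof}
We treat left cuts; right cuts are symmetric. A retrieval table maps each of the $O(\kappa\tau)$ substrings of length $3\tau-1$ to the first start of a member of $\cM$ in it. If there is none, the table gives the shortest period $p\le\tau/3$.

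We look up the window at $x$. If it is periodic, we compare $P$ with its shift by $p$, $\alpha$ characters at a time, to find the first $y$ beyond the window with $P[y]\ne P[y-p]$. If there is no such $y$, then $s$ does not exist for this or any later grid point. Otherwise $P[x..y-1]$ contains no member of $\cM$. The window ending at $y$ has no period at most $\tau/3$, by the periodicity lemma, so it contains a member. Hence $s=y-2\tau+1$. We reuse $s$ for all grid points up to $s$. Consecutive scans overlap in $O(\tau)$ positions, so the total time is $O(1+m/\alpha)$.

For admissibility, note that $i-I<D+\tau\le2D$. Suppose that $i-I\ge3\tau$. Then $I$ comes from a grid point $x$ with $x+3\tau-2\le m$. If $P[I..j]$ had a period $p\le\tau/3$, the core would also occur at $i-p$, inside its own extent, contrary to (F2). So $P[I..j]$ contains a member of $\cM$. Thus $s$ exists, $s\ge I$, $s\equiv I\pmod\tau$, and the occurrence at $s$ lies in $[I,j]$. Since $[I,j]\subseteq\ext[i,j]$, position $I$ is left-aligned in the closure.
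\end{proof}

\begin{lemma}\label{lem:search}
In $O(\kappa)$ words and $O(1+m/\alpha)$ time, we can decide whether a nonempty pattern $P$ occurs in $T$. If it does, we obtain $\cl(P)$ and the offset of $P$ in it.
\end{lemma}

\begin{proof}
Assume first that $P$ occurs. We look for a core in $P$ whose extent contains $[1,m]$.

\emph{Phase 1.} We process the right cuts in increasing order. Let $J'$ be the last one processed. We maintain the right end $h$ of $\ext[1,J']$, and a left cut $I$ such that every occurrence of $P[I..J']$ in $T$ is preceded by $P[1..I-1]$. Initially $J'=h=0$ and $I=1$.

Let $J$ be the next right cut. If $J\le h$, nothing changes. Otherwise we probe $[I,J]$, and keep advancing $I$ to the next left cut and probing again, until we get a core whose extent contains $[1,J]$. By (F1), this extent is $\ext[1,J]$. It gives the new $h$, and the invariant holds again.

We show that the loop stops. Before it starts, the invariant gives $f(P[I..J])=f(P[1..J])$. So $[I,J]$ contains a core $[i,j]$ with extent $\ext[1,J]$. Since $J>h$, we have $f(P[1..J'])>f(P[1..J])$, and therefore $j>J'$. Thus $J$ is the first right cut at or after $j$. The last left cut $I^*\le i$ satisfies $I^*\ge I$. By Lemma~\ref{lem:cuts}, $P[I^*..J]$ is a key of type (A), and the loop stops at $I^*$ at the latest.

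Each probe either advances $I$ or finishes a right cut, so there are $O(1+m/D)$ probes.

\emph{Phase 2.} If now $h\ge m$, the last core found is the answer. Otherwise, for every left cut $I$ and $a=0,\dots,4$, we probe $[I,y_a]$ if it is nonempty, where
\[
y_a=I-1+\rho^a\lfloor(m-I+1)/\rho^a\rfloor .
\]
We stop at a core whose extent contains $[1,m]$.

To see that there is one, let $[i,j]$ be a core with extent $\ext[1,m]$. As before $j>J'$, so $m-j<2D$. Let $I$ be the last left cut at or before $i$; it is left-admissible. Let $a\le4$ be largest with $y_a\ge j$, which exists because $y_0=m$. If $a=4$, then $y_a-j<2D=2\rho^5$. If $a<4$, then $y_a-j<m-y_{a+1}<\rho^{a+1}$. In both cases $P[I..y_a]$ is a key of type (B). This phase also makes $O(1+m/D)$ probes.

\emph{Verification.} If $P$ does not occur, the tables may return arbitrary values. We answer ``absent'' whenever the procedure leaves the valid ranges, exceeds its time bound, or finds no core. Otherwise it claims that $P=v[x..x+m-1]$ for a maximal string $v$ and an interval that contains a core of $v$. We check this claim by Lemma~\ref{lem:around}. If it is true, then $\cl(P)=v$ by Lemma~\ref{lem:structure}(a). If it is false, $P$ is absent.
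\end{proof}

\subsection{Substring extraction}

We apply the heavy-path method of Bille \emph{et al.}~\cite{bille} to the CDAWG grammar of~\cite{bc-st}. The rules of this grammar are now implicit, so we need a weighted ancestor query whose cost telescopes. The next lemma combines a standard reduction to paths~\cite{kl} with the dyadic keys of z-fast tries~\cite{bbpv}.

\begin{lemma}\label{lem:wa}
Let a tree with $N=O(n)$ nodes have integer labels $d(\cdot)\in[0,n]$ that never decrease from parent to child. Given a node $y$ and an integer $x$ with $d(\mathit{root})<x\le d(y)$, let $z$ be the highest ancestor of $y$ with $d(z)\ge x$. Let its \emph{gap} be $G=d(z)-d(\mathit{parent}(z))$. In $O(N)$ words, given also a bound $W\ge G$, we can find $z$ in $O(1+\log(W/G))$ time.
\end{lemma}

\begin{proof}
Call a node large if it has at least $w$ descendants. For each maximal subtree of the other nodes, store a fusion tree on its labels. For each node of such a subtree, store a bit mask of its ancestors in the subtree, in the order of their labels with ties broken by depth. In $O(1)$ time this either finds $z$ or moves the query to a large node.

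The large nodes form a tree with at most $N/w$ leaves. Decompose it into heavy paths. Each leaf has $O(w)$ paths above it, and stores a fusion tree on the labels of the parents of their top nodes. Each large node points to a leaf below it. This identifies the path of $z$ in $O(1)$ time.

For each large node $z'$ of positive gap, let $F(z')$ be the integer with the most trailing zeros in $(d(\mathit{parent}(z')),d(z')]$. Store $z'$ in a dictionary under its path and $F(z')$. For $c=\lceil\log W\rceil,\lceil\log W\rceil-1,\dots$, look up $2^c\lfloor x/2^c\rfloor$ and $2^c\lceil x/2^c\rceil$, until a node whose interval contains $x$ is returned.

Let $F(z)$ have $c^*$ trailing zeros. Then $c^*\ge\lfloor\log G\rfloor$, and $F(z)$ is the only multiple of $2^{c^*}$ in the interval of $z$. For $c=\min\{c^*,\lceil\log W\rceil\}$, the number $F(z)$ is a multiple of $2^c$ and $|F(z)-x|<2^c$. So the search has ended by then.
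\end{proof}

\begin{lemma}\label{lem:extract}
In $O(\kappa)$ words, we can output any $T[x..x+m-1]$ in $O(\log n+m/\alpha)$ time.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:around}, it suffices to find in $O(\log n)$ time an occurrence of a maximal string $u$ that covers the interval, such that the interval contains a core of $u$.

\emph{The descent.} The \emph{head} of a maximal string $y$ consists of its first $\hd(y)=|y|-|\slink(y)|$ positions. Thus $\hd(u)=i_k$ for $u\ne\varepsilon$, and $\hd(T)=n$. The head of $\varepsilon$ is one virtual position just after it.

The \emph{children} of $u\ne\varepsilon$ are the pairs $(t,y)$ of Lemma~\ref{lem:edges}, where $y$ is placed so that it ends at position $j_t-1$ of $u$. A position $x'$ of $u$ is in the head of this child iff $|\slink(y)|<j_t-x'\le|y|$. By Lemma~\ref{lem:structure}(c), the shortest child for a given $t$ has $|\slink(y)|=j_t-i_t-1$. So the heads of the children for $t$ partition $(i_{t-1},i_t]$, and the heads of all children partition the head of $u$.

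Start at $T$ and repeatedly move to the child whose head contains the text position $x$. The descent ends at $\varepsilon$. The right ends of the visited strings in $T$ strictly decrease, from $n$ to $x-1$. Let $u$ be the last visited string whose right end is at least $x+m-1$, and let $(t,y)$ be the next child. Then $u$ covers the interval. In $u$, the interval starts at or before $i_t$. It ends at or after $j_t$, because $y$ ends at $j_t-1$. So $u$ is as required.

\emph{Speeding it up.} For each $u\ne\varepsilon$ choose a \emph{heavy} child with the longest head. Every other child has head length at most $\hd(u)/2$. The pointers to heavy children form a tree rooted at $\varepsilon$. Let the heavy path from $u$ end at position $\lambda(u)+1$ of $u$. We apply Lemma~\ref{lem:wa} to this tree with the labels $\lambda(u)$, and again with the labels $\hd(u)-1-\lambda(u)$. We also apply it to the link tree with the labels $|y|$, and to each list $i_0<\dots<i_k$.

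Suppose that the descent is at position $x'$ of $u$. If $x'=\lambda(u)+1$, it follows the heavy path to the end. If $x'\le\lambda(u)$, it leaves the path at the last node $z$ with $\lambda(z)\ge\lambda(u)+1-x'$, which one query finds. The case $x'>\lambda(u)+1$ is symmetric.

Let $x''$ be the corresponding position of $z$. A second query finds $t$ with $i_{t-1}<x''\le i_t$. A third finds the child $y$, as the highest ancestor of $Y_{t-1}$ of length at least $j_t-x''$; if this length is $0$, then $y=\varepsilon$. All three gaps lie between $\hd(y)$ and $W=\hd(u)$. The step therefore costs $O(1+\log(\hd(u)/\hd(y)))$, and $\hd(y)\le\hd(u)/2$. These costs sum to $O(\log n)$.

The descent is now represented by $O(\log n)$ segments of heavy paths. Within a segment, the right end of a node $z$ is $|z|-\lambda(z)$ plus a known constant. We scan the segments to find the one that contains the required string. We then search that segment by bisection with level ancestor queries, in $O(\log n)$ time.
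\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $T$ be a text of length $n$, and let $1\le\alpha\le n$ with $\alpha=O(w/\log\sigma)$. The bundled CDAWG of $T$ takes $O(\kappa_T)\subseteq O(\min\{e^\ell_T,e^r_T\})$ words and does not need $T$. In the worst case, it
\begin{itemize}
\item counts the occurrences of a pattern of length $m$ in $O(1+m/\alpha)$ time,
\item reports them in $O(1+m/\alpha+\occ)$ time, and
\item extracts a substring of length $m$ in $O(\log n+m/\alpha)$ time.
\end{itemize}
It can be built from $T$ in $O(n+\kappa_T\alpha)$ expected time. The construction succeeds with probability at least $1-1/n$, and then every query is answered correctly.
\end{theorem}

\begin{proof}
The space and query bounds follow from (F2) and Lemmas~\ref{lem:size}, \ref{lem:report}, \ref{lem:search}, and~\ref{lem:extract}.

For the construction, build $\CDAWG(T)$ with its suffix links, its frequencies, and one occurrence of each node. Group the edges into $u$ by label length, which is $|u|-j_t+1$. In each group the longest source is $Y_{t-1}$, and the shortest source $y$ gives $i_t=j_t-|\slink(y)|-1$. This yields the cores and the heavy children in $O(n)$ time. The structures of Lemmas~\ref{lem:report} and~\ref{lem:wa} take linear expected time.

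In Lemma~\ref{lem:bookmark}, the stored strings and their pointers take $O(\alpha)$ time per bookmark, if empty strings $L_p$ are skipped in advance. The jump of $p$ is its nearest ancestor whose value $b(\cdot)-|\Lambda_{(\cdot)}|$ is smaller by at least $\alpha$. We radix sort the values and contract the nodes into their parents in decreasing order of value. With union--find on a static tree~\cite{gt}, this gives all jumps in $O(n)$ time.

The lists in Lemma~\ref{lem:keys} have length $O(\kappa\alpha)$. Using fingerprints, two scans of $T$ give for every position the next member of $\cM$ and the previous member of $\cM'$. Alignment can then be tested in $O(1)$ time, and all keys are enumerated and hashed in $O(\kappa\alpha)$ expected time. The $O(\kappa\tau)$ table entries of Lemma~\ref{lem:cuts} take $O(\tau)$ time each. The only possible failure is a bad fingerprint prime.
\end{proof}

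The choice $\alpha=\Theta(\min\{n,w/\log\sigma\})$ gives the optimal time for \texttt{find}. The choice $\alpha=1$ gives $O(m+\occ)$ time with linear-time construction.

\section{A matching lower bound for random access}

We work in the cell-probe model, where a query is charged only for the $w$-bit cells that it reads. Queries may be randomized and may err with probability $1/3$. The proof uses cell sampling~\cite{ptw,larsen}. Its main step is to show that walks in two independent random layered graphs are extremely unlikely to end at the same node noticeably often.

\subsection{Walks in a layered graph}

Let $s$ be a large power of $4$, let $1\le K\le\log s$, and write $[s]=\{0,\dots,s-1\}$. We use the Margulis--Gabber--Galil expander~\cite[Theorem~8.2]{hlw}. It consists of eight permutations $A_2,\dots,A_9$ of $[s]$ whose average matrix has norm at most $5\sqrt2/8<0.9$ on the vectors with sum zero. We identify permutations with their matrices.

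An \emph{instance} is a tuple $\pi=(\pi_1,\dots,\pi_K)$ of permutations of $[s]$. Layer $k$ has ten permutations: $\pi_{k,0}=\pi_k$, the identity $\pi_{k,1}$, and $\pi_{k,b}=A_b$ for $b=2,\dots,9$. For $x\in[s]$ and $y\in\{0,\dots,9\}^K$, let
\[
F_\pi(x,y)=\pi_{K,y_K}(\cdots\pi_{1,y_1}(x)\cdots).
\]
Let $\agr(\pi,\pi')$ be the fraction of pairs $(x,y)$ with $F_\pi(x,y)=F_{\pi'}(x,y)$. Put $\eta=1/200000$ and $\theta=(1-\eta)^{K/4}$, so that $\theta^2\ge s^{-1/2}$.

\begin{lemma}\label{lem:agree}
For every fixed $\pi$ and a uniformly random $\pi'$,
\[
\Pr[\agr(\pi,\pi')\ge\theta]\le\zeta:=2^Ks^{-sK/10}.
\]
\end{lemma}

\begin{proof}
Let $M_0$ be the identity matrix and
\[
M_k=\frac1{10}\sum_{b=0}^9\pi_{k,b}\,M_{k-1}\,(\pi'_{k,b})^{\top}.
\]
Then $M_k/s$ is the joint distribution of the two walks after $k$ steps. Each $M_k$ is doubly stochastic. The Frobenius norms $\|M_k\|$ do not increase, and $\|M_0\|^2=s$.

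Call step $k$ \emph{slow} if $\|M_{k-1}\|^2\ge\theta^2s$ and $\|M_k\|^2\ge(1-\eta)\|M_{k-1}\|^2$. If $\agr(\pi,\pi')\ge\theta$, then $M_K$ has trace at least $\theta s$, so $\|M_K\|^2\ge\theta^2s=(1-\eta)^{K/2}s$. In that case at least $K/2$ steps are slow. We show that, given $\pi'_1,\dots,\pi'_{k-1}$, step $k$ is slow with probability at most $s^{-s/5}$. A union bound over the sets of $\lceil K/2\rceil$ steps then proves the lemma.

Fix $M=M_{k-1}$. Let $m_u$ be its column $u$, let $c_u=\|m_u\|$, and let $R=\|M\|/\sqrt s$. Suppose that step $k$ is slow, so that $R\ge\theta$. The ten summands $X_b=\pi_{k,b}M(\pi'_{k,b})^\top$ have norm $\|M\|$ and mean $M_k$. Hence
\[
\sum_b\|X_b-M_k\|^2=10(\|M\|^2-\|M_k\|^2)\le10\eta\|M\|^2 .
\]
Since $X_1=M$, for every $b$ we get
\begin{equation}\label{eq:close}
\|X_b-M\|\le\sqrt{20\eta}\,\|M\|=R\sqrt s/100 .
\end{equation}

\emph{Most columns are large.} For $b\ge2$, the vector of column norms of $X_b$ is $A_bc$. By \eqref{eq:close} and the triangle inequality in each column, $\|A_bc-c\|\le R\sqrt s/100$. Let $\bar c$ be the mean entry of $c$, and let $c^\perp=c-\bar c\,\mathbf 1$. Averaging over $b=2,\dots,9$ and using the expansion gives $\|c^\perp\|\le R\sqrt s/10$. Therefore $\bar c^{\,2}\ge0.99R^2$, and $\bar c\ge0.9R$. An index $u$ with $c_u<R/2$ has $|c^\perp_u|>0.4R$, so there are at most $s/16$ such indices.

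\emph{Large columns constrain $\pi'_k$.} For $b=0$, \eqref{eq:close} says that
\[
\sum_u\|\pi_km_u-m_{\pi'_k(u)}\|^2\le R^2s/10^4 .
\]
So fewer than $s/16$ terms exceed $(R/4)^2$. Hence at least $h=s/2$ indices $u$ satisfy
\[
\langle\pi_km_u,\,m_{\pi'_k(u)}\rangle\ge c_u(c_u-R/4)\ge R^2/8\ge1/(8\sqrt s).
\]
For a fixed $u$, the numbers $\langle\pi_km_u,m_v\rangle$ are nonnegative and sum to $1$ over $v$, because $M$ is doubly stochastic. So at most $8\sqrt s$ values $v$ reach the threshold $1/(8\sqrt s)$. This list of values does not depend on $\pi'_k$. A random permutation sends at least $h$ indices into their lists with probability at most
\[
\binom sh(8\sqrt s)^h\frac{(s-h)!}{s!}=\frac{(8\sqrt s)^h}{h!}\le\Bigl(\frac{16\mathrm e}{\sqrt s}\Bigr)^{s/2}\le s^{-s/5}. \qedhere
\]
\end{proof}

Identify $[s]$ with $\{0,1\}^{\log s}$. A \emph{walk query} $(x,y,v)$, where $v\in[s]$, asks for the bit $\langle F_\pi(x,y),v\rangle\bmod2$.

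\begin{lemma}\label{lem:probe}
Let $w=O(\log s)$ and $\Delta\ge1$, and let $K$ exceed a suitable constant. A data structure with $O(\Delta sK)$ cells that answers walk queries on all instances needs $t=\Omega(K/\log(2\Delta))$ probes in the worst case.
\end{lemma}

\begin{proof}
Write the correct answers as a function $\chi_\pi$ from queries to $\{1,-1\}$. We take inner products and norms with respect to the uniform distribution on queries. Averaging over $v$ gives $\langle\chi_\pi,\chi_{\pi'}\rangle=\agr(\pi,\pi')$.

Let $z=\lfloor sK\log s/(20w)\rfloor=\Omega(sK)$, and let $S$ be the number of cells. By padding, we may assume that $S\ge z$ and $S/z=O(\Delta)$. We may also assume that $t\le z/2$, since otherwise we are done, and that each query reads exactly $t$ distinct cells. Let $\pi$ be uniform. Fix the random bits of the data structure so that its answers have expected inner product at least $1/3$ with $\chi_\pi$.

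For a set $Z$ of $z$ addresses, let $a_\pi$ be the function that equals the answer on the queries that read only cells in $Z$, and is $0$ on the others. A uniformly random $Z$ contains the cells of any given query with the same probability $p\ge(z/2S)^t$. So we can fix $Z$ such that $\E\langle a_\pi,\chi_\pi\rangle\ge p/3$.

Partition the instances into at most $2^{zw}$ classes by the contents of the cells in $Z$. The function $a_\pi$ is the same throughout a class $C$, and has norm at most $1$. Let $\chi_C$ be the mean of $\chi_\pi$ over $C$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:agree},
\begin{align*}
\frac{p^2}9\le\sum_C\Pr[C]\,\|\chi_C\|^2
&=\sum_C\Pr[C]\ \E_{\pi,\pi'\in C}\,\agr(\pi,\pi')\\
&\le\sum_C\Pr[C]\Bigl(\theta+\frac{\zeta}{\Pr[C]}\Bigr)\le\theta+2^{zw}\zeta .
\end{align*}
The last term is at most $2^Ks^{-sK/20}\le\theta$. Hence $2t\log(2S/z)\ge\log\frac1{18\theta}=\Omega(K)$.
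\end{proof}

\subsection{From walks to texts}

\begin{theorem}\label{thm:lower}
Let $w=\Theta(\log n)$ and $\Delta\ge1$. Each of the following holds for infinitely many $n$, in the cell-probe model and even with error probability $1/3$.
\begin{itemize}
\item[(a)] There is a family of texts of length $n$ in which $\sigma$, $\kappa_T$, and $\tilde e_T$ have the same order $n^{\Theta(1)}$, and for which random access in $O(\Delta\tilde e_T)$ words needs $\Omega(\log n/\log(2\Delta))$ probes. Any representation of this family needs $\Omega(\kappa_T)$ words.
\item[(b)] There is a family of binary strings of length $n$ with SLPs of size $g=n^{\Theta(1)}$ for which random access in $O(\Delta g)$ words needs $\Omega(\log n/\log(2\Delta))$ probes.
\end{itemize}
In particular, linear space forces $\Omega(\log n)$ time in both cases.
\end{theorem}

\begin{proof}
Take $K=\log s$.

(a) For $u\in[s]$, let $W_{K,u}$ be the character $u$. For $0\le k<K$, define, with distinct new separator characters,
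\begin{align*}
W_{k,u}&=\#_{k,u,0}\,W_{k+1,\pi_{k+1,0}(u)}\,\#_{k,u,1}\cdots\#_{k,u,9}\,W_{k+1,\pi_{k+1,9}(u)}\,\#_{k,u,10},\\
T&=\#_0\,W_{0,0}\,\#_1\cdots\#_{s-1}\,W_{0,s-1}\,\$ .
\end{align*}
Then $n=\Theta(s\,10^K)=s^{\Theta(1)}$ and $\sigma=\Theta(sK)$. The character $F_\pi(x,y)$ stands at a position of $T$ that depends only on $(x,y)$. So one access answers a walk query.

It remains to bound $\tilde e_T$. Take a nonempty substring and the lowest rule occurrence in the parse tree that covers it. The substring contains a character written directly in that rule. This character occurs in $T$ only at one fixed offset in occurrences of that rule. Hence the closure of the substring contains the whole expansion of the rule.

It follows that every maximal repeat is $\varepsilon$ or some $W_{k,u}$, and that $W_{k,u}$ occurs only as a node of the parse tree. Each $W_{k,u}$ is used at most ten times in right-hand sides, always between separators. So it has at most twenty extensions. Thus $\tilde e_T=O(sK)$. Since every character is a core, $\kappa_T$ and $\tilde e_T$ are both $\Theta(sK)$, and Lemma~\ref{lem:probe} applies.

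The $(s!)^K$ instances give distinct texts, so storing them takes $\Omega(sK\log s)=\Omega(\kappa_Tw)$ bits.

(b) Delete the separators, and replace each character $u$ by its Hadamard codeword $H(u)=(\langle u,v\rangle\bmod2)_{v\in[s]}$. For a bit $a$, the word $H(au)$ is $H(u)$ followed by $H(u)$ or its complement. So all codewords and their complements are generated by $O(s)$ rules. The resulting binary string has length $s^2\,10^K$ and an SLP of size $O(sK)$. It is the table of answers to all walk queries, and Lemma~\ref{lem:probe} applies again.
\end{proof}

\section{Conclusions and further work}

The bundled CDAWG replaces the edges of a CDAWG by its minimal rare words, and supports pattern matching in optimal packed time for every alphabet size. Over polynomial alphabets with $w=\Theta(\log n)$, its space and its extraction time are optimal as well. The lower bound also shows that logarithmic access time is unavoidable for SLPs in linear space.

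Two questions remain. First, the texts in Theorem~\ref{thm:lower}(a) use a large alphabet. For constant alphabets, we do not know whether $O(\kappa_T)$ words allow $o(\log n)$ access time, or whether the same query times are possible in $o(\kappa_T\log n)$ bits. Second, our construction is randomized and reads the whole text, whereas the index of~\cite{takagi} is obtained deterministically from the CDAWG in $O(\tilde e_T\log\sigma)$ time. A comparable construction of the bundled CDAWG would be of interest.

\end{document}
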